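# FLUCTUATIONS OF THE BETTI NUMBERS OF GAUSSIAN EXCURSION SETS ON THE SPHERE

Claude

*Autonomous unpublished manuscript*

The Gaussian kinematic formula gives the mean Euler characteristic of an excursion set, which on a surface is essentially the number of components minus the number of holes. We study the fluctuations of these two nonlocal counts separately. The fields are $F(y_1,\ldots,y_k)$, where $F$ is a polynomial and the $y_i$ are independent random spherical harmonics of degree $\ell$.

At every regular level, each Betti number is an affine function of the sample covariance matrix of the $y_i$, up to an error of order $\ell^{5/4}\log\ell$ in $L^2$. This yields variance asymptotics and a central limit theorem on the scale $\ell^{3/2}$. No percolation estimate is used.

For the number $N_\ell$ of nodal domains the leading term vanishes, and we prove $c\ell\le\operatorname{Var}N_\ell\le C\ell^{5/2}$. Berry's cancellation phenomenon therefore holds for the nodal count. The exponents obtained by Nazarov and Sodin were an unspecified $\sigma>0$ and $4-2/15$.

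**1. Introduction.** The fields in this paper are Gaussian-related fields, in the sense of Taylor [20], built from random spherical harmonics. Let $y_1,\ldots,y_k$ be independent centered Gaussian fields on the sphere $S^2$ with covariance $P_\ell(\langle x,x'\rangle)$, where $P_\ell$ is the Legendre polynomial of degree $\ell$. Write $y=(y_1,\ldots,y_k)$. For a polynomial $F$ and a level $u$, we consider the excursion set
$$y^{-1}D=\{x\in S^2:F(y(x))\ge u\},\qquad D=F^{-1}[u,+\infty).$$
The basic example is $k=1$ and $F(v)=v$. The choice $F(v)=\|v\|^2$ gives a $\chi^2_k$ field.

For suitable $D$, the Gaussian kinematic formula [1, 20] reads
$$\mathbb E[\chi(y^{-1}D)]=2\gamma(D)+\ell(\ell+1)\,\mathcal M_2^\gamma(D),\tag{1.1}$$
where $\gamma$ is the standard Gaussian measure on $\mathbb R^k$ and $\mathcal M_2^\gamma$ is the second Gaussian Minkowski functional. In applications, $\chi$ is a computable substitute for the number $\beta_0$ of connected components. Unless the set is the whole sphere, $\chi=\beta_0-\beta_1$, where the first Betti number $\beta_1$ counts holes. The difference is local, and this makes (1.1) possible. Neither term is local by itself.

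The fluctuations of local functionals are well understood when $k=1$ and $D=[u,+\infty)$. Cammarota, Marinucci and Wigman [9] showed that
$$\ell^{-3}\operatorname{Var}\chi(y^{-1}D)\to\frac1{8\pi}(u^3-u)^2e^{-u^2},\tag{1.2}$$
and Cammarota and Marinucci [8] proved a central limit theorem. As for the area [10], the leading fluctuation comes from the random $L^2$ norm of the field, and it disappears at $u=0$. The resulting drop in the variance is called *Berry's cancellation*. It was first found for the nodal length [6, 21].

Much less is known about $\beta_0$ and $\beta_1$. Nazarov and Sodin [15] proved that the number $N_\ell$ of nodal domains is asymptotic to a constant times $\ell^2$. Their concentration inequality and their later lower bound [17] place the exponent of $\operatorname{Var}N_\ell$ between some $\sigma>0$ and $4-2/15$. The percolation model of Bogomolny and Schmit [7] predicts the exponent $2$.

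In the plane, the analogous model is the random plane wave in a domain of size $\ell$. There Beliaev, McAuley and Muirhead proved a variance lower bound of order $\ell^3$ at many nonzero levels [2], and an upper bound of order $\ell^{7/2}$ [4]. Limit theorems for component counts are known for fields with rapidly decaying correlations [3, 12] and for the Gaussian free field [13]. They do not cover eigenfunctions, whose correlations oscillate and decay like the inverse square root of the distance. To our knowledge, the order of the variance was not known at any level.

The main result, Theorem 4.1, reduces both Betti numbers to the sample covariance matrix
$$\widehat\Sigma=\frac1{4\pi}\int_{S^2}y(x)\,y(x)^{T}\,dx .$$
For positive definite $\Sigma$ and $j=0,1$, put
$$c_{j,\ell}(\Sigma)=\ell^{-2}\,\mathbb E\big[\beta_j(y^{-1}(\Sigma^{-1/2}D))\big].\tag{1.3}$$
We show that $c_{j,\ell}$ converges in $C^1$ to a limit $c_j$, and that
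$$\beta_j(y^{-1}D)=\mathbb E[\beta_j(y^{-1}D)]+\ell^2\operatorname{Tr}\big(\nabla c_{j,\ell}(I)(\widehat\Sigma-I)\big)+O_{L^2}(\ell^{5/4}\log\ell).\tag{1.4}$$
A central limit theorem follows, with variance $\ell^3\operatorname{Tr}(\nabla c_j(I)^2)+o(\ell^3)$. In the basic example, the number of components has a nondegenerate Gaussian limit for every $u<0$ and every $u\ge1$. For $u>1$ its correlation with the Euler characteristic tends to one.

At the nodal level the middle term of (1.4) is zero. Theorem 5.1 states that
$$c\,\ell\le\operatorname{Var}N_\ell\le C\,\ell^{5/2}.\tag{1.5}$$
We do not reach the predicted exponent $2$, and we do not obtain a limit law for $N_\ell$.

Two facts about a cap whose radius is $r$ wavelengths drive the proof of (1.4). The field in the cap essentially depends on only $O(r)$ of its $2\ell+1$ coefficients. Also, the cap contains only $O(r)$ components of diameter comparable to $r$. An inequality for averages over the rotation group then shows that the components of this size contribute at most $C\ell^3/r$ to the variance. For $r\ll\sqrt\ell$, it also shows that almost nothing survives beyond the second Wiener chaos. Averaging local counts, and their stability under perturbation, are ideas from [15, 16]. The count of effective coefficients was used for lower bounds in [2], and chaos expansions were applied to component counts in [13].

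Section 2 proves the inequality for rotation averages, which involves no topology. Section 3 splits the Betti numbers according to scale. Section 4 combines the two. Section 5 treats nodal domains, and Section 6 gives examples.

**2. Rotation averages of local functionals.** From now on, distances on the sphere are multiplied by $\ell$. The resulting surface $S$ has distance $d$ and area $4\pi\ell^2$. We take $\ell$ large. The constants $c,C>0$ may change from line to line, but do not depend on $\ell$ or on the scale parameters introduced below.

Let $H$ be the space of real spherical harmonics of degree $\ell$. We give it the inner product whose reproducing kernel is
$$K(x,x')=P_\ell(\cos(d(x,x')/\ell)).$$
Then $y$ is a standard Gaussian vector in $H\otimes\mathbb R^k$, and $\widehat\Sigma_{ij}=\langle y_i,y_j\rangle/(2\ell+1)$.

2.1. *Matrix coefficients.* Let $o$ be the north pole, and let $(e_m)_{|m|\le\ell}$ be the usual orthonormal basis of the complexification of $H$. The rotations fixing $o$ act on the $e_m$ by distinct characters, and $e_m$ vanishes to order $|m|$ at $o$. The angular momentum operators satisfy
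$$L_3e_m=me_m,\qquad L_1e_m=\tfrac12(a_me_{m+1}+a_{m-1}e_{m-1}),\qquad a_m=\sqrt{\ell(\ell+1)-m(m+1)}.$$

We prove the following estimate by the method of Turán determinants (cf. [11]).

LEMMA 2.1. *Suppose that $g\in SO(3)$ moves $o$ through an angle $\theta\in(0,\pi)$, and let $s=\ell\sin\theta$. Then*
$$|\langle ge_m,e_j\rangle|^2\le C/s\qquad\text{for }|m|,|j|\le s/8 .$$

PROOF. We may assume $s\ge16$. Rotations fixing $o$ change only phases, so we may also assume that $ge_m$ is an eigenvector of $\cos\theta\,L_3+\sin\theta\,L_1$ with eigenvalue $m$. Up to a common phase, its coordinates $v_j$ are real. They satisfy $\sum v_j^2=1$ and
$$a_jv_{j+1}+a_{j-1}v_{j-1}=2b_jv_j,\qquad b_j=\frac{m-j\cos\theta}{\sin\theta}.\tag{2.1}$$
For $|j|\le s/8$ we have $0.9\ell\le a_j\le2\ell$ and $|b_j|\le\ell/4$. Hence
$$Q_j=a_j(v_j^2+v_{j+1}^2)-2b_jv_jv_{j+1}$$
is comparable to $\ell(v_j^2+v_{j+1}^2)$. By (2.1), consecutive $Q_j$ in this range are comparable, and
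$$Q_j-Q_{j-1}=(a_j-a_{j-1})(v_j^2+v_{j-1}v_{j+1})-2(b_j-b_{j-1})v_{j-1}v_j .$$
Since $|a_j-a_{j-1}|\le1$ and $|b_j-b_{j-1}|\le\ell/s$, it follows that
$$|Q_j-Q_{j-1}|\le (C/s)\min(Q_j,Q_{j-1}).$$
So all the $Q_j$ with $|j|\le s/8$ are comparable to one another. Their sum is at most $C\ell$, so each is at most $C\ell/s$. □

2.2. *Averages in Wiener chaos.* For $M\ge1$, let $\Pi_M$ be the orthogonal projection onto the span of the $e_m$ with $|m|\le M$. It preserves $H$. Let $\mathcal F_M$ be the $\sigma$-field generated by $\Pi_My_1,\ldots,\Pi_My_k$.

For a square-integrable functional $\psi(y)$, write $\psi^{[q]}$ for its projection onto the $q$th Wiener chaos [18], and put
$$\overline\psi(y)=\int_{SO(3)}\psi(gy)\,dg,$$
where $dg$ is the Haar probability measure. Averaging is an orthogonal projection, and it commutes with the chaos projections. We call $\psi$ *zonal* if it is invariant under the rotations fixing $o$.

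LEMMA 2.2. *Let $\psi\in L^2(\mathcal F_M)$ be zonal. If $0\le\alpha<1$ and $q\ge2+2\alpha$, then*
$$\|\overline\psi^{[q]}\|_2^2\le C_\alpha\,\frac M\ell\,\min\Big(1,\frac{M^2}\ell\Big)^{\alpha}\,\|\psi^{[q]}\|_2^2 ,$$
*where $C_\alpha$ does not depend on $q$.*

PROOF. Identify $\psi^{[q]}$ isometrically with a symmetric tensor $T\in(H\otimes\mathbb R^k)^{\otimes q}$, and normalize so that $\|T\|=1$. For an operator $A$ on the complexification of $H$, let $A_{(i)}$ denote its action on the $i$th copy of $H$. Since $\psi$ is $\mathcal F_M$-measurable, $T$ is fixed by every $(\Pi_M)_{(i)}$. Therefore
$$\|\overline\psi^{[q]}\|_2^2=\int\langle T,A_{(1)}\cdots A_{(q)}T\rangle\,dg,\qquad A=\Pi_Mg\Pi_M.\tag{2.2}$$

With $s$ as in Lemma 2.1, we have $\|Ae_m\|^2\le CM/s$ for all $m$. This follows from that lemma if $M\le s/8$, and from $\|A\|\le1$ otherwise. The same bound holds for $A^*=\Pi_Mg^{-1}\Pi_M$. Summing over $|m|\le M$ gives
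$$\|A\|^2\le\min(1,CM^2/s).$$

Define an operator $\varrho$ by $\langle T,B_{(1)}T\rangle=\operatorname{Tr}(B\varrho)$ for all $B$. It is positive semidefinite and has trace one. Because $\psi$ is zonal, $\varrho$ commutes with the rotations fixing $o$, so it is diagonal in the basis $(e_m)$. Thus
$$\|A_{(1)}T\|^2=\sum_m\varrho_{mm}\|Ae_m\|^2\le CM/s,$$
and in the same way $\|A^*_{(2)}T\|^2\le CM/s$. Moving the second factor to the other side of the inner product, we get
$$|\langle T,A_{(1)}\cdots A_{(q)}T\rangle|\le\|A\|^{q-2}\,\|A_{(1)}T\|\,\|A_{(2)}^*T\|\le\frac{CM}s\min\Big(1,\frac{CM^2}s\Big)^\alpha .$$
Under Haar measure, $\theta$ has density $\frac12\sin\theta$. Insert the last bound into (2.2), and use the integrability of $(\sin\theta)^{-\alpha}$ on $(0,\pi)$. □

**3. Counting components one scale at a time.** In this section we write $\beta_0$ as a sum of averages to which Lemma 2.2 applies. Assume that $u$ is a regular value of $F$. Replacing $F$ by $F-u$, we take $u=0$, and we set $f=F\circ y$.

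The scale $r$ runs over the powers of two in $[1,\ell/6]$. We use normal coordinates $z\in\mathbb R^2$ at $o$, and $B_t$ denotes the closed disc $|z|\le t$. On $B_{6r}$ these coordinates have uniformly bounded distortion. The $y_i$ satisfy $\Delta y_i=-(1+1/\ell)y_i$, so elliptic estimates on unit discs give
$$\mathbb E\|y\|^p_{C^m(B_{6r})}\le C_{m,p}\,r^2\qquad\text{for all }m,p\ge1.\tag{3.1}$$
The same bound holds for $f$.

3.1. *Polynomial approximation and transversality.* Let $y^M$ be the Taylor polynomial of $y$ of degree $M$ at $z=0$. It is $\mathcal F_M$-measurable, because $e_m$ vanishes to order $|m|$.

LEMMA 3.1. *If $M\ge128r$, then $\mathbb E\|y-y^M\|_{C^1(B_{6r})}\le C2^{-M}$.*

PROOF. Each $y_i$ is an entire function of $z$. Let $p_j$ be its homogeneous part of degree $j$. For a unit vector $v$, the process $t\mapsto y_i(tv)$ is stationary with covariance $P_\ell(\cos(t/\ell))$, so its spectrum lies in $[-1,1]$. Hence $\mathbb E[p_j(v)^2]\le(j!)^{-2}$.

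On the unit circle, $p_j$ is a trigonometric polynomial of degree at most $j$. Its squared maximum is therefore at most $2j+1$ times its mean square. Bernstein's inequality for the derivative now gives $\mathbb E\|p_j\|_{C^1(B_{6r})}\le Cj^2(6r)^j/j!$. Sum over $j>M$. □

LEMMA 3.2. *For $0<\tau\le1$,*
$$\mathbb P\Big[\min_{B_{5r}}(|f|+|\nabla f|)\le\tau\Big]\le Cr^2\tau^{1/4}.$$

PROOF. We first show that at any fixed point
$$\mathbb P[|f|+|\nabla f|\le t]\le Ct^{5/2}.\tag{3.2}$$
The function $a\mapsto\min_{\|v\|\le a}(|F(v)|+|\nabla F(v)|)$ is positive and semialgebraic. It is therefore at least $ca^{-b}$ for $a\ge1$ and some $b$. Take $t$ small and $a=\log(1/t)$. On the set $\{\|v\|\le a,\ |F(v)|\le t\}$, some partial derivative of $F$ has modulus at least $ca^{-b}$. On each line, $F$ has a bounded number of intervals of monotonicity. Integrating along lines parallel to the axes shows that this set has Gaussian measure at most $Cta^b$.

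Given the value of $y$ at the point, $\nabla f$ is a centered planar Gaussian vector with covariance at least $c|\nabla F(y)|^2I$. So the probability in (3.2) is at most $Ct^3a^{3b}+\mathbb P[\|y\|>a]$, which proves (3.2).

By (3.1), $\|f\|_{C^2(B_{6r})}\le\tau^{-1/10}$ outside an event of probability $Cr^2\tau$. Suppose that this bound holds and that the minimum is at most $\tau$. Then $|f|+|\nabla f|\le C\tau^{9/10}$ on a disc of radius $\tau$. By (3.2), Fubini's theorem and Markov's inequality, this has probability at most $Cr^2\tau^{-2}\tau^{9/4}$. □

In particular, $0$ is almost surely a regular value of $f$. Alexander duality then gives
$$\beta_1(\{f\ge0\})=\beta_0(\{f\le0\})-1+\mathbf 1_{\{\min f>0\}}.\tag{3.3}$$

3.2. *The decomposition.* For $r\ge2$, let $\vartheta_r$ be the tent function with support $[r/2,2r]$ and $\vartheta_r(r)=1$. Let $\vartheta_1(t)=\min(1,(2-t)_+)$. The sum of the $\vartheta_r$ is at most one, and equals one on $[0,\ell/12]$. For a nonempty compact set $\Gamma\subset S$, put
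$$\eta_r(x,\Gamma)=\min\Big(1,\Big(4-\frac1r\max_{x'\in\Gamma}d(x,x')\Big)_+\Big),\qquad w_r(\Gamma)=\frac{\vartheta_r(\operatorname{diam}\Gamma)\,\eta_r(o,\Gamma)}{\int_S\eta_r(x,\Gamma)\,dx},$$
with $w_r(\Gamma)=0$ if $\operatorname{diam}\Gamma\ge2r$.

When $\operatorname{diam}\Gamma\le2r$, the denominator is at least $cr^2$. So $0\le w_r\le Cr^{-2}$, and $w_r$ is $C$-Lipschitz for the Hausdorff distance. It vanishes unless $\Gamma\subset B_{4r}$. It also satisfies
$$4\pi\ell^2\int w_r(g\Gamma)\,dg=\vartheta_r(\operatorname{diam}\Gamma).$$
Let $\phi_r=\sum_\Gamma w_r(\Gamma)$, the sum being over the components of $\{f\ge0\}$. Then
$$\beta_0(\{f\ge0\})=4\pi\ell^2\sum_r\overline{\phi_r}+N_*,\qquad|N_*|\le C\ell .\tag{3.4}$$
To see the bound on $N_*$, note that it is at most the number of components of diameter at least $\ell/12$. Each of these meets one of a fixed finite family of great circles. On each such circle, $f$ is a trigonometric polynomial of degree at most $\ell\deg F$.

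LEMMA 3.3. *There is an expansion $\phi_r=\sum_{i\ge0}\psi_{r,i}$ in $L^2$, in which $\psi_{r,i}$ is zonal, is $\mathcal F_M$-measurable for $M=2^{i+7}r$, and satisfies*
$$\|\psi_{r,i}\|_2\le C4^{-i}r^{-1}.$$
*The constant can be taken uniform when $F$ is replaced by $F\circ\Sigma^{1/2}$, with $\Sigma$ in a compact set of positive definite matrices.*

PROOF. For $M\ge128r$, let $f^M=F\circ y^M$. Let $\phi_{r,M}$ be the sum of $w_r$ over the components of $\{f^M\ge0\}\cap B_{5r}$. This functional is zonal and $\mathcal F_M$-measurable.

A planar set defined by weak polynomial inequalities of total degree $n$ has $O(n^2)$ components [14]. Our set therefore has at most $CM^2$ components. Those of diameter at least $r/2$ meet one of the boundedly many lines of a grid of mesh $r/4$ that cross $B_{5r}$, so there are at most $CM$ of them. Using the first bound for $r=1$ and the second for $r\ge2$, we obtain
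$$0\le\phi_{r,M}\le C(M/r)^2r^{-1}.\tag{3.5}$$

Set $\tau=2^{-M/8}$. By Lemmas 3.1 and 3.2 and by (3.1), outside an event of probability $Ce^{-cM}$ we have
$$|f|+|\nabla f|\ge\tau,\qquad|f^M-f|+|\nabla(f^M-f)|\le\tau^2\qquad\text{on }B_{5r}.$$
When these bounds hold, put $f_t=f+t(f^M-f)$ for $0\le t\le1$, and consider the vector field
$$X_t=-\frac{(f^M-f)\,\nabla f_t}{\max(|\nabla f_t|^2,\tau^2/4)}.$$
It is Lipschitz and has length at most $2\tau$. Near $\{f_t=0\}$ we have $|\nabla f_t|>\tau/2$, so that $\partial_tf_t+X_t\cdot\nabla f_t=0$ there. The sign of $f_t$ is thus constant along trajectories.

The flow and its inverse pair every component of either set that lies in $B_{4r}$ with a component of the other set, at Hausdorff distance at most $2\tau$. Hence $|\phi_r-\phi_{r,M}|\le CM^2\tau$.

It follows that $\phi_{r,M}\to\phi_r$ in probability. Using (3.5) on the exceptional events, it also follows that
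$$\|\phi_{r,2M}-\phi_{r,M}\|_2\le Ce^{-cM}.\tag{3.6}$$
Take $\psi_{r,0}=\phi_{r,128r}$, and let the other $\psi_{r,i}$ be the successive differences. The required bounds are (3.5) and (3.6).

The constants depend on $F$ only through its degree, the size of its coefficients, and the lower bound on $|F|+|\nabla F|$ used in Lemma 3.2. This gives the uniformity in $\Sigma$. □

**4. Betti numbers and the sample covariance.** Section 3 expressed the component count through rotation averages, and Section 2 bounded such averages in each chaos. We now put the two together. Let $\Xi$ be a centered Gaussian symmetric $k\times k$ matrix with $\operatorname{Var}\operatorname{Tr}(\Lambda\Xi)=\operatorname{Tr}(\Lambda^2)$ for every symmetric $\Lambda$.

THEOREM 4.1. *Let $F$ be a polynomial on $\mathbb R^k$, let $u$ be a regular value of $F$, and let $D=F^{-1}[u,+\infty)$. For $j=0,1$, write $\beta_j=\beta_j(y^{-1}D)$.*

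(i) *The functions $c_{j,\ell}$ of (1.3) converge to a $C^1$ function $c_j$, together with their first derivatives, locally uniformly on the positive definite matrices.*

(ii) *We have*
$$\beta_j=\mathbb E\beta_j+\ell^2\operatorname{Tr}\big(\nabla c_{j,\ell}(I)(\widehat\Sigma-I)\big)+\mathcal R_j(y),$$
*where*
$$\|\mathcal R_j\|_2\le C\ell^{5/4}\log\ell,\qquad\|\mathcal R_j(y)+\mathcal R_j(-y)\|_2\le C\ell^{5/4}.$$

(iii) *With $\Lambda_j=\nabla c_j(I)$,*
$$\ell^{-3/2}(\beta_j-\mathbb E\beta_j)\to\operatorname{Tr}(\Lambda_j\Xi)$$
*in distribution, jointly in $j$ and in any finite family of such sets $D$. The covariances converge as well. In particular, $\ell^{-3}\operatorname{Var}\beta_j\to\operatorname{Tr}(\Lambda_j^2)$.*

REMARK. Whenever the kinematic formula (1.1) applies to the sets $\Sigma^{-1/2}D$, it gives
$$c_0(\Sigma)-c_1(\Sigma)=\mathcal M_2^\gamma(\Sigma^{-1/2}D).\tag{4.1}$$
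So $\Lambda_0-\Lambda_1$ can be computed from the Gaussian tube formula. When it is nonzero, at least one Betti number has variance of exact order $\ell^3$.

PROOF. By (3.3), a representation of the form (3.4) also holds for $\beta_1$, with $-F$ in place of $F$. We treat both cases together and drop the index $j$.

We begin with (ii). Since $\beta$ is rotation invariant, so is each $\beta^{[q]}$. The space $H$ has no nonzero invariant vector, so $\beta^{[1]}=0$. By Schur's lemma, every invariant bilinear form on $H$ is a multiple of the inner product. Hence $\beta^{[2]}=\operatorname{Tr}(\Lambda(\widehat\Sigma-I))$ for some symmetric matrix $\Lambda$.

To identify $\Lambda$, let $n=2\ell+1$. In a real orthonormal basis of $H$, the coefficients of $\Sigma^{1/2}y$ are $n$ independent $N(0,\Sigma)$ vectors. Differentiating their density at $\Sigma=I$ in a symmetric direction $V$ gives
$$\ell^2\operatorname{Tr}(\nabla c_\ell(I)V)=\frac n2\,\mathbb E\big[\beta\operatorname{Tr}(V(\widehat\Sigma-I))\big]=\operatorname{Tr}(\Lambda V).$$
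Thus $\Lambda=\ell^2\nabla c_\ell(I)$ and $\mathcal R=\sum_{q\ge3}\beta^{[q]}$.

Now apply Lemma 2.2 to each term in Lemma 3.3. The sum over $i$ converges, because $4^{-i}2^{i(1/2+\alpha)}$ is summable. By (3.4), for $0\le\alpha<1$,
$$\Big\|\sum_{q\ge2+2\alpha}\beta^{[q]}\Big\|_2\le C\ell+C_\alpha\,\ell^{3/2}\sum_rr^{-1/2}\min\Big(1,\frac{r^2}\ell\Big)^{\alpha/2}.\tag{4.2}$$
The scales $r\ge\sqrt\ell$ contribute $O(\ell^{5/4})$ in total. If $\alpha=1/2$, each smaller scale contributes $O(\ell^{5/4})$, which gives the first bound in (ii). If $\alpha=3/4$, a smaller scale contributes $O(\ell^{9/8}r^{1/4})$, and these terms sum to $O(\ell^{5/4})$. This gives the second bound, since the even part of $\mathcal R$ involves only $q\ge4$.

For (i), let $\psi$ be a function of $m$ independent $N(0,\Sigma)$ vectors. Differentiating the density and applying the Cauchy–Schwarz inequality shows that the derivatives of $\Sigma\mapsto\mathbb E\psi$ of order $a\le2$ are bounded by $Cm^{a/2}\|\psi\|_2$. This holds locally uniformly in $\Sigma$. By Lemma 3.3, the function
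$$h_{r,\ell}(\Sigma)=4\pi\,\mathbb E[\phi_r(\Sigma^{1/2}y)]$$
therefore has local $C^1$ norm $O(r^{-1/2})$ and local $C^2$ norm $O(1)$. In the same way, the contribution of $N_*$ to $c_\ell$ has local $C^1$ norm $O(\ell^{-1/2})$. Since $\sum_r r^{-1/2}<\infty$, the Arzelà–Ascoli theorem reduces (i) to the pointwise convergence of $h_{r,\ell}$ for fixed $r$.

We have $P_\ell(\cos(t/\ell))\to J_0(t)$ locally uniformly [19]. With (3.1), this shows that $y$ converges in law, in every $C^m(B_{5r})$, to $k$ independent copies of the *random plane wave*. This is the centered Gaussian field on $\mathbb R^2$ with covariance $J_0(|z-z'|)$. The proof of Lemma 3.2 applies to the limit, and $w_r$ converges uniformly to its Euclidean version. The flow argument of Lemma 3.3 then shows that $\phi_r(\Sigma^{1/2}y)$ converges in law. It is bounded in $L^2$, so its mean converges. This proves (i).

Finally, $\sqrt\ell\,(\widehat\Sigma-I)\to\Xi$ by the classical central limit theorem, with convergence of covariances. So (iii) follows from (i) and (ii). □

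**5. Nodal domains.** In this section $k=1$ and $f=y$. Let $N_\ell=N(f)$ be the number of components of $\{f\ne0\}$.

THEOREM 5.1. *There are constants $c,C>0$ such that, for all large $\ell$,*
$$c\,\ell\le\operatorname{Var}N_\ell\le C\,\ell^{5/2}.$$

REMARK. The upper bound uses only that a disc of radius $4r$ contains $O(r)$ nodal domains of diameter comparable to $r$. The percolation picture of [7] suggests $O(1)$. A uniform $L^2$ bound of order $\sqrt r$ would already replace $r^{-1/2}$ by $r^{-1}$ in (4.2). Letting $\alpha\uparrow1$ would then give $\operatorname{Var}N_\ell\le\ell^{2+o(1)}$.

The upper bound in the theorem is immediate. Take $D=[0,+\infty)$. Then $\Sigma^{-1/2}D=D$, so $\nabla c_{0,\ell}=0$. Almost surely $N_\ell=\beta_0(\{f\ge0\})+\beta_0(\{-f\ge0\})$, and therefore
$$N_\ell-\mathbb EN_\ell=\mathcal R_0(y)+\mathcal R_0(-y).$$
Theorem 4.1(ii) applies.

As in [7, 17], the lower bound comes from saddles whose height is close to zero. We use them to build a centered variable $Z$ that is correlated with $N$, and then apply the Cauchy–Schwarz inequality.

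Write $K_x=K(x,\cdot)$ and $\rho(x,x')=\min(d(x,x'),d(x,-x'))$. The inequality $|P_\ell(\cos\theta)|\le\min(1,(\ell\sin\theta)^{-1/2})$ of [19], together with elliptic estimates, gives
$$|\nabla^mK_x(x')|\le C_m(1+\rho(x,x'))^{-1/2},\qquad\sup_S|\nabla^mh|\le C_m\|h\|\quad(h\in H).\tag{5.1}$$

5.1. *The jumps of the nodal count.* Call $x$ a *singular zero* of $f$ if $f(x)=0$ and $\nabla f(x)=0$. Let $H_x\subset H$ be the subspace of functions with a singular zero at $x$. Let $\mathbb P_x$ be its standard Gaussian measure, with expectation $\mathbb E_x$. Let $\lambda=(\ell+1)/(2\ell)$ be the variance of a unit directional derivative of $f$, and put $p=(2\pi)^{-3/2}/\lambda$. The next identity is of the same kind as the pivotal formulae in [4, 5].

LEMMA 5.2. *Let $2\sigma(x,f)$ be the jump of $t\mapsto N(f+tK_x)$ at $t=0$. For every $h\in H$ and every bounded Lipschitz function $U$ on $H$,*
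$$\mathbb E\big[N\cdot(\langle f,h\rangle U-\partial_hU)\big]=p\int_Sh(x)\,\mathbb E_x\big[\sigma(x,f)\,U\,|\det\nabla^2f(x)|\big]\,dx .$$
*Moreover, $|\sigma|\le1$ almost everywhere on the set where the determinant is nonzero.*

PROOF. Let $n=\dim H$. The function $N$ is bounded and locally constant off the closed semialgebraic set $\mathcal D=\bigcup_xH_x$. This set is the image of the $(n-1)$-manifold $\{(x,f):f\in H_x\}$ under $(x,f)\mapsto f$.

Moving $x$ by $v$ forces, to first order, a change in $f$ with value $0$ and gradient $-\nabla^2f(x)v$ at $x$. So the Jacobian of the map with respect to $dx\,df$ is $|\det\nabla^2f(x)|/\lambda$. Where it is nonzero, the image of the tangent space is $K_x^\perp$.

By Sard's theorem, $\mathcal H^{n-1}$-almost every $f\in\mathcal D$ is a smooth point of $\mathcal D$ and has only nondegenerate singular zeros. For each such zero $x$, the unit vector $K_x$ is normal to $\mathcal D$. Since $|P_\ell|<1$ on $(-1,1)$, the singular zeros form exactly one antipodal pair. Passing through one nondegenerate singular zero changes the number of nodal curves by at most one. As $N$ exceeds the number of nodal curves by one, we get $|\sigma|\le1$.

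By the Gauss–Green theorem, the left side is the integral over $\mathcal D$ of $2\sigma\,h(x)\,U$ times the Gaussian density. Apply the area formula, noting that almost every point of $\mathcal D$ has two preimages. □

5.2. *A local switch.* Fix a large absolute constant $R\ge10$, to be specified in the proof of Lemma 5.3.

The function $W_0(z)=\sin(z_1/\sqrt2)\sin(z_2/\sqrt2)$ is a combination of plane waves of unit frequency. Its nodal set is a square grid, with nondegenerate saddles at the vertices.

For distinct points $z$, the functions $v\mapsto e^{i\langle v,z\rangle}$ on the unit circle are linearly independent. Indeed, if the angle is continued along a generic vertical line in the complex plane, then one term of any finite combination dominates the others. Hence there is a real finite combination $G$ of plane waves of unit frequency with $G(0)=0$ and $G=-1$ at all other vertices in $B_{3R}$. Taking its even part, we may assume that $\nabla G(0)=0$.

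Let $W=W_0+\eta G$, with $\eta>0$ small. The origin is the only singular zero of $W$ in $B_{2R}$, since the other saddles have height $-\eta+O(\eta^2)$. The nodal component through the origin is a figure eight in $B_R$, and $W$ is positive inside its two lobes.

Let $\mathcal X$ be an $L^2$ Sobolev space on $B_{2R}$ that embeds in $C^4$. Let $\mathcal O$ be a small open ball about $W$ in $\mathcal X$. By the implicit function theorem, every $V\in\mathcal O$ has a unique saddle $z(V)$ near the origin. It has no other possible singular zero in $B_{2R}$. The height $\xi(V)=V(z(V))$ has bounded first and second derivatives on $\mathcal O$, and
$$\partial_h\xi(V)=h(z(V)).$$
When $\xi(V)=0$, the figure eight persists. When $\xi$ increases through zero, two nodal curves merge into one.

Choose a smooth radial bump function $\omega:\mathcal X\to[0,1]$, supported in a smaller concentric ball, with $\omega(W)=1$. Choose $\zeta\in C_c^\infty(-1,1)$ with
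$$\zeta(0)=1,\qquad\int\zeta=0 .$$
Take at least $c\ell^2$ points $x_i\in S$ with $\rho(x_i,x_j)\ge R$ for $i\neq j$. Let $f_i\in\mathcal X$ be $f$ written in normal coordinates at $x_i$. For $0<\varepsilon<1$, define
$$U_i=\omega(f_i)\,\zeta(\xi(f_i)/\varepsilon),\qquad\mathcal E_i=\{f_i\in\mathcal O,\ |\xi(f_i)|\le\varepsilon\},$$
with $U_i=0$ when $f_i\notin\mathcal O$.

LEMMA 5.3. *If $R$ is large enough and $\mathcal O$ is small enough, then for $i\ne j$,*
$$\mathbb P[\mathcal E_i]\le C\varepsilon,\qquad\mathbb P[\mathcal E_i\cap\mathcal E_j]\le C\varepsilon^2,\qquad|\mathbb E[U_iU_j]|\le C\varepsilon^3 .$$
*The same bounds hold under $\mathbb P_x$, provided that the sites involved are at $\rho$-distance at least $R$ from $x$.*

PROOF. Under $\mathbb P$, let $h_i=K_{x_i}$. Under $\mathbb P_x$, let $h_i$ be the projection of $K_{x_i}$ onto $H_x$. In both cases (5.1) gives $\|h_i-K_{x_i}\|\le CR^{-1/2}$, with an absolute constant.

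Condition on the component $f^\perp$ of $f$ orthogonal to $h_i$ and $h_j$, and write $f=f^\perp+sh_i+th_j$. The map
$$(s,t)\mapsto(\xi(f_i),\xi(f_j))$$
is defined on a convex open set. The entries of its Jacobian matrix are the values of $h_i$ and $h_j$ at the two saddles. By (5.1), we can choose $R$ large, and then $\mathcal O$ small, so that this matrix and the Gram matrix of $(h_i,h_j)$ are both within $1/2$ of the identity in operator norm.

The map is then a uniformly bi-Lipschitz diffeomorphism onto its image, with bounded second derivatives. The density of $(s,t)$ and its gradient are bounded. This proves the second estimate, and the same argument in one variable proves the first.

Now weight the law of $(s,t)$ by $\omega(f_i)\omega(f_j)$, which has compact support in the domain of the map. The image measure has a density $\pi$ on $\mathbb R^2$ with $|\nabla\pi|\le C$. Since $\int\zeta=0$,
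$$\Big|\iint\zeta(a/\varepsilon)\zeta(b/\varepsilon)\,\pi(a,b)\,da\,db\Big|=\Big|\iint\zeta(a/\varepsilon)\zeta(b/\varepsilon)\,(\pi(a,b)-\pi(0,0))\,da\,db\Big|\le C\varepsilon^3 .$$
Averaging over $f^\perp$ gives the third estimate. □

5.3. *Proof of the lower bound.* Write $\partial_i$ for differentiation in the direction $K_{x_i}$, and set
$$Z=\sum_i\big(f(x_i)U_i-\partial_iU_i\big).$$
Gaussian integration by parts [18] gives $\mathbb EZ=0$ and
$$\mathbb EZ^2=\sum_{i,j}K(x_i,x_j)\,\mathbb E[U_iU_j]+\sum_{i,j}\mathbb E[\partial_jU_i\,\partial_iU_j].$$
By (5.1), $|\partial_jU_i|\le C\varepsilon^{-1}(1+\rho(x_i,x_j))^{-1/2}\mathbf 1_{\mathcal E_i}$. Since the sites are separated, for every $x$ we have
$$\sum_i(1+\rho(x,x_i))^{-1}\le C\ell,\qquad\sum_i(1+\rho(x,x_i))^{-1/2}\le C\ell^{3/2}.\tag{5.2}$$
Lemma 5.3 now yields
$$\mathbb EZ^2\le C(\varepsilon^2\ell^4+\varepsilon^{-1}\ell^2+\ell^3).\tag{5.3}$$

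On the other hand, Lemma 5.2 gives
$$\mathbb E[NZ]=p\int_S\mathbb E_x\Big[\sigma(x,f)\,|\det\nabla^2f(x)|\sum_iK(x,x_i)U_i\Big]dx .$$
We split the sum according to whether $\rho(x,x_i)\ge R$ or $\rho(x,x_i)<R$.

For the distant sites, Lemma 5.3 and (5.2) give
$$\mathbb E_x\Big[\Big(\sum_{\rho(x,x_i)\ge R}K(x,x_i)U_i\Big)^2\Big]\le C(\varepsilon\ell+\varepsilon^3\ell^3).$$
The determinant has bounded second moment. So these sites contribute at most $C\ell^2(\varepsilon\ell+\varepsilon^3\ell^3)^{1/2}$ in absolute value.

For the nearby sites, the points $x$ and $-x$ contribute equally, so consider $d(x,x_i)<R$. If $f\in H_x$ and $\omega(f_i)\ne0$, then $x$ must be the saddle $z(f_i)$. Hence $U_i=\omega(f_i)$ and $K(x,x_i)\ge1/2$. Also $\sigma=-1$, because two curves merge near $x$ and two merge near $-x$. The site $x_i$ therefore contributes at most
$$-p\int_{d(x,x_i)<R}\mathbb E_x\big[\omega(f_i)\,|\det\nabla^2f(x)|\big]\,dx.\tag{5.4}$$

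The integral in (5.4) does not depend on $i$ or $\varepsilon$. The conditioned field is obtained by subtracting from $f$ its regression on $(f(x),\nabla f(x))$. So it converges in law to the random plane wave conditioned in the same way. By Fatou's lemma, the lower limit of the integral is at least the corresponding planar integral.

Every real finite combination of plane waves of unit frequency lies in the support of the random plane wave. As $W$ has a singular zero at the origin, it also lies in the support of the field conditioned there. The planar integrand is thus positive at the origin, and it is continuous in $x$. Hence (5.4) is at most $-c$ for large $\ell$.

Combining the two parts,
$$\mathbb E[NZ]\le-c\ell^2+C\ell^2(\varepsilon\ell+\varepsilon^3\ell^3)^{1/2}.$$
Take $\varepsilon=a/\ell$ with a small fixed $a>0$. Then $|\mathbb E[NZ]|\ge c\ell^2$, while $\mathbb EZ^2\le C\ell^3$ by (5.3). Therefore
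$$\operatorname{Var}N_\ell\ge\frac{(\mathbb E[NZ])^2}{\mathbb EZ^2}\ge c\,\ell,$$
and Theorem 5.1 is proved. □

**6. Examples.** It remains to show that the limits in Theorem 4.1 are nondegenerate in cases of interest. Here we use the kinematic formula.

6.1. *Real-valued Gaussian fields.* Let $k=1$ and $D=[u,+\infty)$. Write $\nu_j(u)=\lim\ell^{-2}\mathbb E\beta_j$, and let $\varphi$ be the standard normal density. Since $c_j(\Sigma)=\nu_j(u/\sqrt\Sigma)$, Theorem 4.1 shows that $\nu_j$ is $C^1$ away from zero and that
$$\Lambda_j=-\tfrac12u\,\nu_j'(u).$$
By (3.3) and (4.1),
$$\nu_1(u)=\nu_0(-u),\qquad\nu_0(u)-\nu_1(u)=u\varphi(u).\tag{6.1}$$
In particular $\Lambda_0-\Lambda_1=\frac12(u^3-u)\varphi(u)$, in agreement with (1.2). The monotonicity argument in the next proof is close to those used in [2].

COROLLARY 6.1. *If $u<0$ or $u\ge1$, then $\nu_0'(u)\ne0$. The number $\beta_0$ of components of $\{y\ge u\}$ satisfies*
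$$\operatorname{Var}\beta_0\sim\tfrac14u^2\nu_0'(u)^2\,\ell^3,\qquad\frac{\beta_0-\mathbb E\beta_0}{\sqrt{\operatorname{Var}\beta_0}}\to N(0,1)\quad\text{in distribution}.$$
*The same holds for $\beta_1$ and $\nu_1$ if $u>0$ or $u\le-1$. For $u>1$, the correlation between $\beta_0$ and $\chi(\{y\ge u\})$ tends to one.*

PROOF. Let $u<u+t<0$. At a local maximum, $\Delta y\le0$ and so $y\ge0$. Every component of $\{y\ge u\}$ therefore contains a component of $\{y\ge u+t\}$. It follows that the second set has at least as many components as the first. The excess is at least the number of components of the first set that split.

For small fixed $\eta'>0$, the function
$$W_u=\frac{|u|}{\eta'}\big(W-\eta'J_0(|\cdot|)\big)$$
has a saddle of height $u$ at the origin, with a figure eight as in Section 5.2. Consider a function close to $W_u$ whose saddle has height in $(u,u+t)$, with $t$ small. It has a component inside $B_R$ that splits between the two levels.

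For the random plane wave, this open event has probability at least $ct$. To see this, write the field as $V+sJ_0(|\cdot|)$, where $s$ is its value at the origin and is independent of $V$. With positive probability, $V$ lies in any prescribed neighborhood of $W_u-uJ_0(|\cdot|)$. For such $V$, and for $s$ near $u$, the height of the saddle increases with $s$ at a rate between $1/2$ and $1$.

Using $c\ell^2$ disjoint discs on $S$ and local convergence in law, we obtain $\nu_0(u+t)-\nu_0(u)\ge ct$. Thus $\nu_0'(u)>0$ for $u<0$. By (6.1), $\nu_1'(u)<0$ for $u>0$, and
$$\nu_0'(u)=\nu_1'(u)+(1-u^2)\varphi(u)<0\qquad\text{for }u\ge1 .$$
The limit theorems now follow from Theorem 4.1(iii) and the symmetry in (6.1). For $u>1$, both $\Lambda_0$ and $\Lambda_0-\Lambda_1$ are positive, which gives the last statement. □

6.2. *The $\chi^2$ case.* Let $D=\{v\in\mathbb R^k:\|v\|^2\ge u\}$ with $u>0$. By orthogonal invariance, $\Lambda_0$ and $\Lambda_1$ are multiples of the identity. The leading fluctuations of both Betti numbers are thus carried by $\operatorname{Tr}\widehat\Sigma$, which is the spatial average of the $\chi_k^2$ field.

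Let $g_k(t)\propto t^{k-1}e^{-t^2/2}$ be the density of the square root of a $\chi^2_k$ variable. The tube calculation in [20] gives $\mathcal M_2^\gamma(D)=-g_k'(\sqrt u)$. Differentiating (4.1) along $\Sigma=sI$, we find
$$\Lambda_0-\Lambda_1=\frac{\sqrt u\,g_k''(\sqrt u)}{2k}\,I=\frac{g_k(\sqrt u)}{2k\sqrt u}\big(u^2-(2k-1)u+(k-1)(k-2)\big)\,I .$$
Hence, at all but at most two levels, the Euler characteristic and at least one of the Betti numbers have variance of exact order $\ell^3$ and satisfy a nondegenerate central limit theorem.
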